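\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{geometry}

\title{Renormalized volume decreases under Dehn filling and degree one maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TS}{\mathcal{T}(S)}
\newcommand{\CPS}{\mathcal{CP}(S)}
\newcommand{\CP}{\C\mathbf{P}^1}
\newcommand{\sF}{\sigma_{\mathcal F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introdegree}{Theorem \ref{degree}}
\newtheorem*{introdehn}{Corollary \ref{dehn}}
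\newtheorem*{introformula}{Theorem \ref{formula}}
\newtheorem*{introhandle}{Corollary \ref{handle}}

\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

We prove that the renormalized volume of a hyperbolic $3$-manifold strictly decreases under every hyperbolic Dehn filling with fixed conformal boundary. More generally, it decreases under every map that is a conformal diffeomorphism at infinity. The loss is at least half the $L^1$ distance between the two projective structures at infinity, and the factor one half is optimal. These results follow from a topological formula for the infimum, over Teichm\"uller space, of the difference between the renormalized volumes of two manifolds with the same boundary.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The volume of a hyperbolic $3$-manifold of finite volume is a measure of its topological complexity. By theorems of Gromov and Thurston \cite{Gro,Thu}, it strictly decreases under Dehn filling, and also under any degree one map that is not homotopic to an isometry. For manifolds of infinite volume there is a substitute, the renormalized volume, which depends on the conformal structure at infinity as well as on the topology. It is a K\"ahler potential for the Weil--Petersson metric \cite{TT,KS} and it is the classical action of three-dimensional gravity. The purpose of this article is to extend the two theorems of Gromov and Thurston to the renormalized volume.

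\begin{center}
\rule{120pt}{.5pt}
\end{center}

Let $S$ be a closed oriented surface whose components have genus at least $2$. By a \emph{filling} of $S$ we mean a geometrically finite hyperbolic $3$-manifold $M$ without rank one cusps whose conformal boundary $\partial_c M$ is identified with $S$. We write $\bar M$ for its compactification, $V_R(M)$ for its renormalized volume and $Z_M$ for the complex projective structure on $\partial_c M$. Every point $X$ of the Teichm\"uller space $\TS$ is the conformal boundary of a quasiconformal deformation $M_X$ of $M$, and we set $V_M(X)=V_R(M_X)$.

How do the functions $V_M$ and $V_N$ of two fillings compare? In gravity this is the problem of deciding which filling of a Riemann surface dominates the others, see \cite{Yin,MRW,CGS}. The most basic case is the one where $N$ is a Dehn filling of $M$. When the cores of the filling are sufficiently short geodesics, $M$ and $N$ are joined by a path of cone-manifolds. Bromberg \cite{Bro} and Bridgeman--Bromberg \cite{BB} used such paths to bound the change in the projective boundary, and Bridgeman--Brock--Bromberg \cite{BBB2} applied drilling estimates to the renormalized volume. No such path is known for a general Dehn filling, and the method says nothing about degree one maps. In another direction, for incompressible boundary the infimum of $V_M$ is given by the simplicial volume of the double of $M$ \cite{BBB1,VP}. This compares $\inf V_M$ with $\inf V_N$, but not $V_M(X)$ with $V_N(X)$. To our knowledge, the sign of $V_M(X)-V_N(X)$ was not known in general, even for Dehn fillings. We prove:

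\begin{introdegree}
Let $M$ and $N$ be fillings, and let $f:\bar M\to\bar N$ be a continuous map that restricts to a biholomorphism $\partial_cM\to\partial_cN$. Then
\begin{equation}
V_R(M)-V_R(N)\;\geqslant\;\frac12\,\|Z_M-f^*Z_N\|_1~.
\end{equation}
The constant $\frac12$ is optimal. Moreover, $V_R(M)=V_R(N)$ if and only if $f$ is homotopic to an isometry.
\end{introdegree}

Here $Z_M-f^*Z_N$ is the holomorphic quadratic differential given by the Schwarzian derivative, and $\|\cdot\|_1$ is the $L^1$ norm. The boundaries may be compressible or disconnected. In particular, we get a drilling estimate with no hypothesis on the lengths of the drilled curves:

\begin{introdehn}
If $N$ is obtained from $M$ by Dehn filling at least one cusp, and $M$ and $N$ have the same conformal boundary, then
\begin{equation}
V_R(N)<V_R(M)\quad\text{and}\quad \|Z_M-Z_N\|_1\leqslant 2\big(V_R(M)-V_R(N)\big)~.
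\end{equation}
\end{introdehn}

Both statements come from a formula that holds for any two fillings of $S$. Call \emph{meridian} of $M$ an essential simple closed curve on $S$ that is null-homotopic in $\bar M$. For a pants decomposition $P$ of $S$, let $v_M(P)$ be half the simplicial volume of the double of $\bar M$ along $S\setminus P$, normalized so as to extend hyperbolic volume. This is a topological invariant of the pair $(\bar M,P)$.

\begin{introformula}
Let $M$ and $N$ be fillings of $S$. If some meridian of $M$ is not a meridian of $N$, then $V_M-V_N$ is not bounded below. Otherwise
\begin{equation}
\inf_{X\in\TS}\big(V_M(X)-V_N(X)\big)=\inf_P\big(v_M(P)-v_N(P)\big)~,
\end{equation}
where $P$ ranges over the pants decompositions of $S$ that contain no meridian of $N$.
\end{introformula}

Thus there is a topological criterion for one filling to have smaller renormalized volume than another for all conformal structures. The expectation that handlebodies dominate \cite{Yin,MRW} is confirmed for the following class of competitors:

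\begin{introhandle}
Let $S$ be connected of genus $g$ and let $M$ be a filling of $S$ that is not a handlebody. Assume that there is a homomorphism from $\pi_1(M)$ to the free group of rank $g$ whose composition with $\pi_1(S)\to\pi_1(M)$ is onto. Then there is a Schottky filling $H$ of $S$ such that $V_H<V_M$ on all of $\TS$.
\end{introhandle}

The proof of Theorem \ref{formula} combines three facts.
\begin{itemize}
\item[\textbf{(i)}] The differential of $V_M-V_N$ is the real part of the difference of two holomorphic families of projective structures. Hence $V_M-V_N$ is pluriharmonic.
\item[\textbf{(ii)}] When a pants decomposition $P$ without meridians is pinched, $V_M$ tends to $v_M(P)$.
\item[\textbf{(iii)}] Every thick surface lies at bounded Teichm\"uller distance from a surface on which such a pants decomposition is pinched by a prescribed amount.
\end{itemize}
Fact \textbf{(i)} is known: it expresses that $V_M$ and $V_N$ are potentials for the same K\"ahler form \cite{TT}. Fact \textbf{(ii)} is close to the continuity theorems of Guillarmou--Moroianu--Rochon \cite{GMR} and Vargas Pallete \cite{VP}; we prove the version that we need. The use of \textbf{(iii)} goes back to McMullen's proof of the density of maximal cusps \cite{McM1}. What ties them together is Harnack's inequality. If a pluriharmonic function is very close to its infimum at one point, then it is close to its infimum on a large ball around that point. So the infimum can be computed on pinched surfaces, where the renormalized volume is topological.

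\begin{center}
\rule{120pt}{.5pt}
\end{center}

\emph{Structure of the paper:} Section \ref{sec:fillings} recalls what we need about projective structures and the renormalized volume. Section \ref{sec:simplicial} introduces the invariant $v_M(P)$. In section \ref{sec:stretch} we follow the renormalized volume as cylinders on the boundary are stretched, and we prove \textbf{(ii)}. The results stated above are proved in section \ref{sec:compare}.

\section{Fillings, projective structures and the renormalized volume}\label{sec:fillings}

\subsection{Teichm\"uller space and projective structures}

Throughout, $S$ is a nonempty closed oriented surface whose components have genus at least $2$. Its Teichm\"uller space $\TS$, its space $\CPS$ of marked complex projective structures and its mapping class group are the products of those of its components. We refer to \cite{Dum} for background.

Tangent vectors at $X\in\TS$ are represented by Beltrami differentials $\mu$, and covectors are holomorphic quadratic differentials $\varphi$. In a local coordinate $x+iy$, the pairing and the $L^1$ norm are
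\begin{equation}
\langle\varphi,\mu\rangle=\int_X\varphi\,\mu\;dx\,dy~,\qquad \|\varphi\|_1=\int_X|\varphi|\;dx\,dy~.
\end{equation}
If $\|\mu\|_\infty=1$, solving the Beltrami equation for $t\mu$ gives a holomorphic map $t\mapsto X_{t\mu}$ from the unit disk to $\TS$. Every point at Teichm\"uller distance $r$ from $X$ is of the form $X_{t\mu}$ with $\frac{1+t}{1-t}=e^{2r}$.

We say that $X$ is \emph{$\varepsilon$-thick} if its hyperbolic metric has no closed geodesic shorter than $\varepsilon$. The mapping class group acts cocompactly on the set of $\varepsilon$-thick surfaces (Mumford). A surface at distance at most $r$ from an $\varepsilon$-thick one is $\varepsilon e^{-2r}$-thick (Wolpert).

If $Z_1$ and $Z_2$ are projective structures on $X$, then $Z_1-Z_2$ denotes the Schwarzian derivative of the developing map of $Z_1$ in the charts of $Z_2$. With this operation, $\CPS\to\TS$ is a holomorphic affine bundle modeled on $T^*\TS$. So the difference of two holomorphic sections is a holomorphic $1$-form on $\TS$. We write $\sF(X)$ for the Fuchsian structure on $X$; the section $\sF$ is not holomorphic.

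We will often use the Kraus--Nehari inequality: the Schwarzian derivative of a univalent function on a Euclidean disk of radius $r$ has modulus at most $6/r^2$ at the center.

\subsection{Fillings}

Let $M=\HH^3/\Gamma$ be a connected oriented hyperbolic $3$-manifold that is geometrically finite and has no rank one cusps. Let $\Omega\subset\CP$ be the domain of discontinuity of $\Gamma$ and let $\partial_cM=\Omega/\Gamma$. Then $M$ is the interior of a compact aspherical manifold $\bar M$, whose boundary consists of $\partial_cM$ and one torus for each cusp.

\begin{defin}
A \emph{filling} of $S$ is such a manifold $M$, together with an orientation preserving identification of $S$ with $\partial_cM$.
\end{defin}

By Ahlfors--Bers theory, each $X\in\TS$ determines a quasiconformal deformation $M_X$ of $M$ with conformal boundary $X$. The projective structure $\beta_M(X)=Z_{M_X}$ depends holomorphically on $X$, so that $\beta_M:\TS\to\CPS$ is a holomorphic section.

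We denote by $V_C(M)$ the volume of the convex core of $M$ and by $L(M)$ the length of its bending lamination. The \emph{Thurston metric} at a point of $\Omega$ is the infimum of the Poincar\'e metrics of the round disks in $\Omega$ that contain this point. It descends to $\partial_cM$, where it dominates the hyperbolic metric and has area $2\pi|\chi(S)|+L(M)$. The normal flow identifies $\partial_cM$ with the boundary of the $r$-neighborhood of the convex core. Lengths on that surface lie between $\sinh r$ and $\cosh r$ times Thurston lengths. The complement of the convex core is determined up to isometry by $Z_M$.

\begin{lemma}\label{bounds}
For every $r>0$ there is a constant $C(r)$ with the following property. If the Poincar\'e metric of $\Omega$ has injectivity radius at least $r$ everywhere, then $Z_M-\sF(\partial_cM)$ has pointwise hyperbolic norm at most $C(r)$, and the Thurston metric is at most $C(r)$ times the hyperbolic metric.
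\end{lemma}

\begin{proof}
The uniformizing map of each component of $\Omega$ is univalent on every hyperbolic disk of radius $r$. The first bound follows from the Kraus--Nehari inequality and the second from Koebe's one quarter theorem.
\end{proof}

\subsection{The renormalized volume}

The renormalized volume $V_R(M)$ is the finite part of the volume enclosed by the Epstein surfaces of the hyperbolic metric on $\partial_cM$, see \cite{KS}. We use the normalization of \cite{BBB1}, in which it vanishes for Fuchsian groups of closed surfaces. By construction, $V_R(M)-V_C(M)$ is computed in the complement of the convex core, so it depends only on $Z_M$. Apart from this, we need only the following two results.

\begin{theorem}[\cite{TT,KS}; see \cite{GMR} for manifolds with cusps]\label{variation}
The function $V_M(X)=V_R(M_X)$ is smooth on $\TS$, and
\begin{equation}
dV_M(\mu)=\re\,\langle\beta_M(X)-\sF(X),\mu\rangle~.
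\end{equation}
\end{theorem}

\begin{theorem}[\cite{Sch,BBB1}]\label{core}
For every filling $M$,\footnote{These inequalities are obtained by comparing the $W$-volumes of the hyperbolic metric and of the Thurston metric. The comparison takes place outside the convex core, and is unaffected by rank two cusps or by compressibility of the boundary.}
\begin{equation}
V_C(M)-\tfrac12L(M)\leqslant V_R(M)\leqslant V_C(M)-\tfrac14L(M)~.
\end{equation}
\end{theorem}

The Fuchsian section disappears when two fillings are compared:

\begin{coro}\label{pluri}
If $M$ and $N$ are fillings of $S$, then $d(V_M-V_N)=\re(\beta_M-\beta_N)$. Since $\beta_M-\beta_N$ is a holomorphic $1$-form, $V_M-V_N$ is pluriharmonic.\footnote{In particular $\beta_M-\beta_N$ is closed. By \cite[section 3.3]{Lou}, this means that the two sections define the same cotangent symplectic structure on $\CPS$.}
\end{coro}

\section{Simplicial volume and pants decompositions}\label{sec:simplicial}

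\subsection{Simplicial volume}

Let $W$ be a compact oriented $3$-manifold whose boundary is a union of tori. We write $\|W\|$ for its relative simplicial volume multiplied by the volume of the regular ideal tetrahedron.

\begin{theorem}[Gromov, Thurston, Soma \cite{Gro,Thu,Som}]\label{gromov}~
\begin{enumerate}
\item If the interior of $W$ is hyperbolic of finite volume, then $\|W\|=\vol(W)$. If $W$ is Seifert fibered, then $\|W\|=0$.
\item $\|W\|$ is additive under gluing along incompressible tori.
\item $\|W\|$ does not increase under Dehn filling, nor under degree one maps of pairs $(W,\partial W)\to(W',\partial W')$.
\end{enumerate}
\end{theorem}

We will also need the case of equality, in the following form. It is a special case of volume rigidity for representations.

\begin{theorem}[Thurston, Dunfield, Francaviglia \cite{Thu,Dun,Fra}]\label{rigid}
Let $W$ and $W'$ have hyperbolic interiors of the same finite volume. Let $W^*$ be obtained from $W$ by Dehn filling a possibly empty set of boundary tori, and let $(W^*,\partial W^*)\to(W',\partial W')$ be a map of degree one. Then the induced homomorphism $\pi_1(W)\to\pi_1(W')$ is injective.
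\end{theorem}

\subsection{The volume of a pants decomposition}

\begin{defin}
Let $M$ be a filling of $S$ and $P$ a pants decomposition of $S$. Remove from $S$ an open annulus around each curve of $P$, and let $D_PM$ be the double of $\bar M$ along the remaining pairs of pants. Its boundary is a union of tori. We set
\begin{equation}
v_M(P)=\tfrac12\,\|D_PM\|~.
\end{equation}
\end{defin}

In the next lemma, nothing is assumed about the behavior of $f$ on the boundary tori. This is what allows us to treat Dehn fillings and degree one maps together.

\begin{lemma}\label{monotone}
Let $M$ and $N$ be fillings of $S$ and let $f:\bar M\to\bar N$ restrict to the identity of $S$. After a homotopy relative to $S$, the map $f$ extends to a degree one map $(M^*,\partial M^*)\to(\bar N,\partial\bar N)$, where $M^*$ is obtained from $\bar M$ by Dehn filling a possibly empty set of tori. Consequently $v_M(P)\geqslant v_N(P)$ for every $P$.
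\end{lemma}

\begin{proof}
Let $T$ be a boundary torus of $\bar M$. If $f_*$ is injective on $\pi_1(T)$, its image lies in a cusp subgroup of $\pi_1(N)$. As $\bar N$ is aspherical, we can then homotope $f$ near $T$ so that it sends $T$ into a boundary torus of $\bar N$. Otherwise, since $\pi_1(N)$ is torsion-free, the kernel contains a primitive class. We fill $T$ along this class and extend $f$ over the solid torus, again by asphericity.

The result is a map of pairs. The only part of $\partial M^*$ that it sends to $S$ is $S$ itself, so its degree is one. Doubling it gives a degree one map from a Dehn filling of $D_PM$ to $D_PN$, and Theorem \ref{gromov} applies.
\end{proof}

\subsection{Pants decompositions without meridians}

\begin{lemma}\label{level}
Let $N$ be a filling of $S$. There are a pants decomposition $P_0$ and a finite index subgroup $G$ of the mapping class group such that, for all $g\in G$, no curve of $gP_0$ is a meridian of $N$.
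\end{lemma}

\begin{proof}
Let $G$ be the subgroup that acts trivially on $H_1(S;\Z/2)$. It is enough to find a pants decomposition of each component $S'$ of $S$ whose curves are all nonzero in $H_1(\bar N;\Z/2)$.

The kernel of $H_1(S';\Z/2)\to H_1(\bar N;\Z/2)$ is isotropic for the intersection form, so some Lagrangian subspace $\Lambda$ meets it trivially. Take a pants decomposition of $S'$ by nonseparating curves. Their classes are nonzero and span an isotropic subspace. The mapping class group of $S'$ surjects onto the symplectic group of $H_1(S';\Z/2)$, so some mapping class moves these classes into $\Lambda$.
\end{proof}

\section{Stretching cylinders}\label{sec:stretch}

\subsection{Complex stretching}

A \emph{cylinder of height $h$} on $X$ is an embedded essential annulus together with a conformal identification with
\begin{equation}
\{w=x+iy~:~0<x<h\}\,/\,2\pi i\Z~.
\end{equation}
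Let $A_1,\dots,A_k$ be disjoint cylinders on $X$, of heights $h_1,\dots,h_k$. For $t=(t_1,\dots,t_k)$ with $\re t_j>0$, let $X(t)\in\TS$ be defined by the Beltrami differential that equals $\frac{t_j-h_j}{t_j+h_j}\frac{d\bar w}{dw}$ on $A_j$ and vanishes elsewhere. The map $t\mapsto X(t)$ is holomorphic.

The function $\frac{t_j}{h_j}x+iy$ is a conformal coordinate on $A_j\subset X(t)$. So $A_j$ has been replaced by a cylinder of height $\re t_j$, glued with a twist of angle $\operatorname{Im}t_j$. Adding $2\pi i$ to $t_j$ only changes the marking, by a Dehn twist.

We fix once and for all $h_0=10\pi$.

\begin{lemma}\label{thick}
There is $\varepsilon>0$, depending only on $S$, such that every point of $\TS$ is of the form $X(t_1,\dots,t_k)$, where $X$ is $\varepsilon$-thick, the $k\geqslant0$ cylinders on $X$ are pairwise nonhomotopic and have height $h_0$, and the $t_j$ are real and at least $h_0$.
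\end{lemma}

\begin{proof}
Let $Y\in\TS$. Around each simple closed geodesic of length less than $\varepsilon_0$, consider the collar bounded by the two equidistant curves of length $1$. If the universal constant $\varepsilon_0<\frac12$ is small enough, these collars are cylinders of height at least $h_0$. By the collar lemma, their $\frac12$-neighborhoods are disjoint annuli. Let $X$ be obtained by reducing all their heights to $h_0$. It remains to see that $X$ is uniformly thick.

Give $X$ the conformal metric that is flat with circumference $1$ on the cylinders and equals the hyperbolic metric of $Y$ elsewhere. Its area is bounded in terms of $S$. Suppose that an essential closed curve has length less than $\varepsilon_0$. If it meets a cylinder, it stays in the $\frac12$-neighborhood of that cylinder, where essential curves have length at least $1$. If it meets no cylinder, then on $Y$ it is homotopic into one of the collars and lies outside of it, so again its length is at least $1$. Hence there is no such curve. All extremal lengths on $X$ are therefore bounded below in terms of $S$, and so are all hyperbolic lengths.
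\end{proof}

\subsection{Variation of the renormalized volume}

The divergence of the renormalized volume when a meridian is pinched was studied by Schlenker--Witten \cite{SW} and Giovannini \cite{Gio}. We need the following differential version, which has a short proof.

\begin{propo}\label{derivative}
There is a universal constant $C_0$ with the following property. Let $M$ be a filling of $S$ and let $A$ be a cylinder on $X\in\TS$. Set $e=1$ if the core of $A$ is a meridian of $M$, and $e=0$ otherwise. Then for real $h\geqslant h_0$,
\begin{equation}
\left|\frac{d}{dh}V_M(X(h))+\frac{\pi}{2}\,e\right|\leqslant\frac{C_0}{h^2}~.
\end{equation}
\end{propo}

\begin{proof}
Let $w$ be the coordinate on the cylinder $A\subset X(h)$, which has height $h$. The velocity of the path is the Beltrami differential $\frac1{2h}\frac{d\bar w}{dw}$, supported on $A$. Let $s_M(w)$ and $s_{\mathcal F}(w)$ be the Schwarzian derivatives, with respect to $w$, of the developing maps of $\beta_M(X(h))$ and $\sF(X(h))$. They are holomorphic functions on $A$, so their means $c_M$ and $c_{\mathcal F}$ over a circle $\{x=\text{const}\}$ do not depend on the circle. By Theorem \ref{variation},
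\begin{equation}
\frac{d}{dh}V_M(X(h))=\pi\re(c_M-c_{\mathcal F})~.
\end{equation}

The Fuchsian developing map is univalent on the strip $\{0<x<h\}$ that covers $A$. The Kraus--Nehari inequality along the middle line gives $|c_{\mathcal F}|\leqslant24/h^2$. If $e=0$, then $\pi_1(A)$ injects into the torsion-free group $\pi_1(M)$. The strip then embeds in $\Omega$, and $|c_M|\leqslant24/h^2$ for the same reason.

If $e=1$, the developing map $g$ is defined and univalent on $A$ itself. Compose it with a M\"obius transformation so that $0$ and $\infty$ lie in different components of $\CP\setminus g(A)$. After exchanging them if necessary, $F=\log g$ is univalent on the strip and satisfies $F(w+2\pi i)=F(w)+2\pi i$. Koebe's growth theorem, applied to this identity on disks of radius $4\pi$, gives
\begin{equation}
\tfrac14\leqslant|F'(w)|\leqslant\tfrac94\qquad\text{for }4\pi\leqslant x\leqslant h-4\pi~.
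\end{equation}
The function $F'-1$ is holomorphic on $A$ and has mean zero. Its Fourier expansion shows that $F'-1$, $F''$ and $F'''$ are $O(e^{-h/2})$ on the middle circle. There we obtain
\begin{equation}
s_M=\frac{F'''}{F'}-\frac32\Big(\frac{F''}{F'}\Big)^2-\frac12(F')^2=-\frac12+O(e^{-h/2})~.
\end{equation}
In both cases
\begin{equation}\label{mean}
c_M=-\frac e2+O(h^{-2})
\end{equation}
with a universal implied constant, and the proposition follows.
\end{proof}

\subsection{Pinching a pants decomposition}

We say that $X$ is \emph{$h$-pinched along $P$} if the curves of $P$ are the cores of disjoint cylinders on $X$ of height at least $h$. We write $|P|=\frac32|\chi(S)|$ for the number of curves.

\begin{propo}\label{pinch}
Let $M$ be a filling of $S$ and let $P$ be a pants decomposition that contains no meridian of $M$. If $X$ is $h$-pinched along $P$ with $h\geqslant h_0$, then
\begin{equation}
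|V_M(X)-v_M(P)|\leqslant\frac{C_0|P|}{h}~.
\end{equation}
\end{propo}

Note that $D_PM$ is not assumed to be hyperbolic. The curves of $P$ may be homotopic to each other in $\bar M$, or be proper powers, or be homotopic into cusps.

\begin{proof}
Let $X_n=X(n,\dots,n)$. By Proposition \ref{derivative}, $V_M(X_n)$ converges to a limit $v$ with $|V_M(X)-v|\leqslant C_0|P|/h$. We have to show that $v=v_M(P)$, and we may pass to subsequences. Let $M_n=M_{X_n}$, let $C_n$ be its convex core and let $\hat C_n$ be the closed unit neighborhood of $C_n$. The normal flow identifies $\hat C_n$ with $\bar M$ minus its boundary tori.

\medskip
\noindent\emph{Step 1: the boundary.} The hyperbolic lengths of the curves of $P$ tend to zero, so $X_n$ converges geometrically to a union of thrice-punctured spheres. For large $n$, every closed geodesic of $X_n$ shorter than a universal constant is a power of a curve of $P$, hence is nontrivial in $\pi_1(M)$. So the injectivity radius of the domain of discontinuity is bounded below, and Lemma \ref{bounds} applies uniformly.

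In particular, the differentials $\beta_M(X_n)-\sF(X_n)$ are uniformly bounded in hyperbolic norm. A thrice-punctured sphere carries no nonzero bounded holomorphic quadratic differential, so they tend to zero uniformly on each thick part of $X_n$. The developing maps, normalized at a point of the thick part, therefore converge to the identity of the unit disk. It follows that the ratio of the Thurston metric to the hyperbolic metric tends to $1$ on each thick part. This ratio is bounded and thin parts have small area, so comparing areas gives $L(M_n)\to0$. By Theorem \ref{core},
\begin{equation}\label{limitcore}
\vol(C_n)\longrightarrow v~.
\end{equation}

It also follows that $\vol(\hat C_n)$ is bounded and that $\partial\hat C_n$ is uniformly bi-Lipschitz to $X_n$. Along a sequence of points of $\partial\hat C_n$, the injectivity radius of $M_n$ tends to zero if and only if that of $X_n$ does. One implication holds because $P$ contains no meridian. The other holds because the outward normal flow of an embedded disk in $\partial\hat C_n$ is embedded in $M_n$.

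\medskip
\noindent\emph{Step 2: geometric limits.} The injectivity radius of $M_n$ is uniformly bounded above on $C_n$. Indeed, every point of $C_n$ is the origin of a geodesic ray contained in $C_n$. If the injectivity radius at that point exceeds $R$, the unit neighborhood of the initial segment of length $R-1$ embeds in $\hat C_n$, whose volume is bounded.

Let $x_n\in C_n$ be points at which the injectivity radius is bounded below. A subsequence of $(M_n,x_n)$ converges geometrically to a manifold $M_\infty$. Thanks to the upper bound, the limit sets converge as well \cite[Proposition 2.4]{McM2}. So the convex cores converge, and the boundaries of their unit neighborhoods converge in the $C^1$ sense on compact sets.

The unit neighborhood of the core of $M_\infty$ has finite volume, so $M_\infty$ is geometrically finite \cite{Bow}. It is not elementary: otherwise its core would be a closed geodesic, and the connected set $C_n$ would lie in a solid torus for large $n$. By Step 1, each boundary component of the unit neighborhood of the core is bi-Lipschitz to a geometric limit of the $X_n$, that is, to a thrice-punctured sphere. Such a surface supports no bending lamination, so the core of $M_\infty$ has totally geodesic boundary. The core may be two-dimensional, in which case it is a thrice-punctured sphere.

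Fix $\delta_0$ smaller than the Margulis constant. As $\vol(\hat C_n)$ is bounded, the $\delta_0$-thick part of $C_n$ is covered by a bounded number of unit balls. After extraction, we can choose points $x_n^1,\dots,x_n^k$ in it whose mutual distances tend to infinity, and such that the whole $\delta_0$-thick part of $C_n$ stays within bounded distance of them. We may assume that $(M_n,x_n^j)$ converges to a manifold $M^j$ as above, with convex core $C^j$.

For every $\delta>0$, the $\delta$-thick part of $C_n$ also stays within bounded distance of the points $x_n^j$. Indeed, a geometric limit based at $\delta$-thick points is not elementary, so its core meets the interior of its $\delta_0$-thick part.

\medskip
\noindent\emph{Step 3: the thick and thin pieces.} Take $\delta$ so small that the $\delta$-thin part of each $M^j$ consists of standard cusp neighborhoods. Let $K^j$ be the $\delta$-thick part of the unit neighborhood of $C^j$. It is compact. Its boundary consists of pairs of pants and of cusp cross-sections, namely an annulus for each rank one cusp and a torus for each rank two cusp.

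For large $n$, geometric convergence identifies the $\delta$-thick part of $\hat C_n$ with the disjoint union of the $K^j$. By Step 1, the pairs of pants in the $\partial K^j$ correspond bijectively to the components of $S\setminus P$. The rest of $\partial\hat C_n$ thus consists of one annulus around each curve of $P$.

Every other piece $U$ of $\hat C_n$ is the intersection of $\hat C_n$ with a Margulis tube or a cusp of $M_n$. Being the quotient of a convex set, $U$ is a solid torus in the first case and is homeomorphic to $T^2\times[0,\infty)$ in the second. There are two possibilities for the torus $\partial U$:
\begin{itemize}
\item[(a)] It is the cross-section of a rank two cusp of some $M^j$.
\item[(b)] It is a cyclic union of annuli, which are alternately cross-sections of rank one cusps and annuli around curves of $P$.
\end{itemize}

The distance to the core geodesic of a tube, and the outward Busemann function of a cusp, have unit gradient and Laplacian at least $2$. The divergence theorem gives $\vol(U)\leqslant\frac12\area(\partial U)$. The total area of the cross-sections and of the annuli around $P$ tends to zero when $n\to\infty$ and then $\delta\to0$. Together with (\ref{limitcore}), this shows that
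\begin{equation}\label{sumcores}
v=\sum_j\vol(C^j)~.
\end{equation}

\medskip
\noindent\emph{Step 4: the double.} Let $W^j$ be the double of $K^j$ along its pairs of pants. If $C^j$ is two-dimensional, $W^j$ is the product of a pair of pants and a circle. Otherwise its interior is homeomorphic to the double of $C^j$, which is hyperbolic of volume $2\vol(C^j)$.

Let $W_n^j\subset D_PM$ be the union of $W^j$ and the two copies of the adjacent pieces of type (a). It is obtained from $W^j$ by Dehn filling a possibly empty set of tori. The slopes tend to infinity, because a given nontrivial element of $\pi_1(M^j)$ remains nontrivial in $M_n$ for large $n$. By Thurston's hyperbolic Dehn surgery theorem \cite{Thu}, $W_n^j$ has incompressible boundary for large $n$ and $\|W_n^j\|\to2\vol(C^j)$.

The annuli on a piece of type (b) are parallel, and they are nontrivial in that piece since $P$ contains no meridian. So the piece has a Seifert fibration in which they are vertical. Each torus of $\partial W^j$ that comes from a rank one cusp is the union of two such annuli. Let $\Sigma$ be the union of collars of these tori and of the two copies of all pieces of type (b). Then $\Sigma$ is Seifert fibered. Each of its components has at least two boundary tori, one facing some $W_n^j$ and one coming from a curve of $P$. Hence $\partial\Sigma$ is incompressible in $\Sigma$.

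Thus $D_PM$ is obtained by gluing $\Sigma$ and the $W_n^j$ along incompressible tori. By Theorem \ref{gromov}, $\|D_PM\|=\sum_j\|W_n^j\|$ for all large $n$. Letting $n\to\infty$ and using (\ref{sumcores}), we get $\|D_PM\|=2v$.
\end{proof}

\section{Comparing renormalized volumes}\label{sec:compare}

\subsection{A minimum principle}

\begin{lemma}\label{harnack}
Let $u$ be a nonnegative pluriharmonic function on $\TS$, and write $du=\re\varphi$ where $\varphi$ is a $(1,0)$-form. If $X$ and $Y$ are at Teichm\"uller distance at most $r$, then
\begin{equation}
u(Y)\leqslant e^{2r}u(X)\qquad\text{and}\qquad\|\varphi(X)\|_1\leqslant2u(X)~.
\end{equation}
\end{lemma}

\begin{proof}
If $\|\mu\|_\infty=1$, then $t\mapsto u(X_{t\mu})$ is nonnegative and harmonic on the unit disk. Harnack's inequality gives $u(X_{t\mu})\leqslant\frac{1+t}{1-t}u(X)$ for $0\leqslant t<1$, which is the first claim. Differentiating at $t=0$ gives $\re\langle\varphi(X),\mu\rangle\leqslant2u(X)$, and we take the supremum over $\mu$.
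\end{proof}

\begin{theorem}\label{formula}
Let $M$ and $N$ be fillings of $S$. If some meridian of $M$ is not a meridian of $N$, then $V_M-V_N$ is not bounded below. Otherwise
\begin{equation}
\inf_{X\in\TS}\big(V_M(X)-V_N(X)\big)=\inf_P\big(v_M(P)-v_N(P)\big)~,
\end{equation}
where $P$ ranges over the pants decompositions of $S$ that contain no meridian of $N$.
\end{theorem}

\begin{proof}
Let $D=V_M-V_N$, which is pluriharmonic by Corollary \ref{pluri}. If a meridian of $M$ is not a meridian of $N$, we stretch a cylinder around it, and $D\to-\infty$ by Proposition \ref{derivative}.

Assume from now on that every meridian of $M$ is a meridian of $N$. Let $m$ and $c$ be the infima on the left and on the right. By Proposition \ref{pinch}, each number $v_M(P)-v_N(P)$ is a limit of values of $D$, so $m\leqslant c$. To prove that $m\geqslant c$, we may assume that $c$ is finite.

Take $P_0$ and $G$ as in Lemma \ref{level}. For each $h\geqslant h_0$, choose a surface $Y_h$ that is $h$-pinched along $P_0$. Then $gY_h$ is $h$-pinched along $gP_0$, and Proposition \ref{pinch} gives
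\begin{equation}\label{orbit}
D(gY_h)\geqslant c-\frac{2C_0|P_0|}{h}\qquad\text{for all }g\in G~.
\end{equation}
As $G$ has finite index, every $\varepsilon$-thick surface lies within a distance $R(\varepsilon,h)$ of the orbit $GY_h$.

\medskip
\noindent\emph{Step 1: $D$ is bounded below.} Let $\varepsilon$ be given by Lemma \ref{thick}. An $\varepsilon$-thick surface is joined to a point of $GY_{h_0}$ by a Teichm\"uller segment of bounded length. This segment consists of uniformly thick surfaces, so $\|\beta_M-\beta_N\|_1$ is uniformly bounded along it by Lemma \ref{bounds}. By Corollary \ref{pluri} and (\ref{orbit}), $D$ is bounded below on the set of $\varepsilon$-thick surfaces.

Because of our assumption on meridians, Proposition \ref{derivative} gives $\frac{d}{dh}D\geqslant-2C_0/h^2$ whenever a cylinder of height $h\geqslant h_0$ is stretched. In the notation of Lemma \ref{thick}, it follows that
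\begin{equation}
D(X(t_1,\dots,t_k))\geqslant D(X)-\frac{2C_0|P_0|}{h_0}~.
\end{equation}
Hence $m>-\infty$.

\medskip
\noindent\emph{Step 2: $m$ is approached on thick surfaces.} Let $u$ be harmonic near the closed half-plane $\{\re t\geqslant h_0\}$ and bounded below on it. Then the infimum of $u$ on the half-plane equals its infimum on the boundary line. To see this, apply the minimum principle to $u+\eta\log|t|$ and let $\eta>0$ tend to zero.

Apply this successively to each variable of $D(X(t_1,\dots,t_k))$, with $X$ as in Lemma \ref{thick}. We find that $m$ is the infimum of $D$ over the surfaces $X(t)$ such that $\re t_j=h_0$ for all $j$. Up to Dehn twists, such a surface has $|\operatorname{Im}t_j|\leqslant\pi$, so it lies at universally bounded distance from the $\varepsilon$-thick surface $X$. Therefore there are $\varepsilon'>0$ and $\varepsilon'$-thick surfaces $X_n$ with $D(X_n)\to m$.

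\medskip
\noindent\emph{Step 3: conclusion.} Fix $h\geqslant h_0$ and let $R=R(\varepsilon',h)$. Choose $g_n\in G$ such that $g_nY_h$ is within distance $R$ of $X_n$. By (\ref{orbit}) and Lemma \ref{harnack} applied to $D-m$,
\begin{equation}
c-\frac{2C_0|P_0|}{h}-m\;\leqslant\;D(g_nY_h)-m\;\leqslant\;e^{2R}\big(D(X_n)-m\big)~.
\end{equation}
Letting $n\to\infty$ and then $h\to\infty$, we obtain $c\leqslant m$.
\end{proof}

\subsection{Degree one maps}

\begin{theorem}\label{degree}
Let $M$ and $N$ be fillings, and let $f:\bar M\to\bar N$ be a continuous map that restricts to a biholomorphism $\partial_cM\to\partial_cN$. Then
\begin{equation}\label{main}
V_R(M)-V_R(N)\;\geqslant\;\frac12\,\|Z_M-f^*Z_N\|_1~.
\end{equation}
The constant $\frac12$ is optimal. Moreover, $V_R(M)=V_R(N)$ if and only if $f$ is homotopic to an isometry.
\end{theorem}

\begin{proof}
Use $f$ to regard $M$ and $N$ as fillings of the same surface $S$, and let $D=V_M-V_N$.

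\medskip
\noindent\emph{The inequality.} Every meridian of $M$ is a meridian of $N$, and $v_M(P)\geqslant v_N(P)$ for all $P$ by Lemma \ref{monotone}. By Theorem \ref{formula}, $D\geqslant0$ on $\TS$. Corollary \ref{pluri} and Lemma \ref{harnack} then give $\|\beta_M-\beta_N\|_1\leqslant2D$ at every point, which is (\ref{main}).

\medskip
\noindent\emph{Optimality.} Let $\bar N$ be a handlebody of genus at least $2$. By \cite{Mye}, it contains a knot whose exterior $\bar M$ is hyperbolizable and has incompressible boundary. Let $f$ be the inclusion. Stretch a cylinder around a meridian of $N$ to height $h$. By Proposition \ref{derivative}, $D=\frac\pi2h+O(1)$. Integrating over the cylinder and using (\ref{mean}), we get
\begin{equation}
\|\beta_M-\beta_N\|_1\geqslant2\pi h\,|c_M-c_N|=\pi h+O(1)~.
\end{equation}
So $\frac12$ cannot be replaced by a larger constant.

\medskip
\noindent\emph{Rigidity.} Isometric manifolds have the same renormalized volume. Conversely, assume that $V_R(M)=V_R(N)$. By Lemma \ref{harnack}, $D$ vanishes identically, so $\beta_M=\beta_N$ on all of $\TS$. Since $V_R-V_C$ depends only on the projective boundary, $V_C(M_X)=V_C(N_X)$ for every $X$.

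By a theorem of Brooks \cite{Brooks}, there is an $X$ such that the projective surface $\beta_M(X)$ carries a finite circle packing whose interstices are all triangular. To each interstice is attached the dual disk, whose boundary passes through its three vertices. Remove from $M_X$ the half-spaces bounded by the disks of the packing and by the dual disks. What remains is a manifold with corners $Q_M$ of finite volume that contains the convex core. Its faces are totally geodesic, come in two families and meet at right angles. Doubling $Q_M$ along one family and then along the other gives a hyperbolic manifold $W_M$ of finite volume.

The same packing lies on $\beta_N(X)$, and it defines $Q_N$ and $W_N$. The parts of $Q_M$ and $Q_N$ outside the convex cores are isometric, so $\vol(W_M)=\vol(W_N)$. Topologically, $Q_M$ and $Q_N$ are obtained from $\bar M$ and $\bar N$ by removing the boundary tori and the tangency points of the packing, and they have the same pattern of faces on $S$. Hence four copies of the map of Lemma \ref{monotone} fit together into a degree one map from a Dehn filling of $W_M$ to $W_N$. By Theorem \ref{rigid}, $\pi_1(W_M)\to\pi_1(W_N)$ is injective. As $W_M$ retracts onto $Q_M$, it follows that $f_*:\pi_1(M)\to\pi_1(N)$ is injective. It is also onto, because the map of Lemma \ref{monotone} has degree one.

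We now return to the original hyperbolic structures. The restriction of $f$ to $\partial_cM$ lifts to a biholomorphism between the two domains of discontinuity, equivariant for the isomorphism $f_*$. By Marden's isomorphism theorem \cite{Mar}, such a map is the restriction of a M\"obius transformation. So $f_*$ is induced by an isometry, and $f$ is homotopic to it by asphericity.
\end{proof}

\begin{remark}
We do not treat maps that restrict to nontrivial coverings of the boundary components. The preimage of a pants decomposition is then no longer a pants decomposition, and Proposition \ref{pinch} does not apply to it.
\end{remark}

\subsection{Dehn filling and handlebodies}

\begin{coro}\label{dehn}
If $N$ is obtained from $M$ by Dehn filling at least one cusp, and $M$ and $N$ have the same conformal boundary, then
\begin{equation}
V_R(N)<V_R(M)\quad\text{and}\quad \|Z_M-Z_N\|_1\leqslant 2\big(V_R(M)-V_R(N)\big)~.
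\end{equation}
\end{coro}

\begin{proof}
Apply Theorem \ref{degree} to the inclusion $\bar M\to\bar N$. It is not homotopic to an isometry, because it kills the filling slopes, which are nontrivial in $\pi_1(M)$.
\end{proof}

\begin{coro}\label{handle}
Let $S$ be connected of genus $g$ and let $M$ be a filling of $S$ that is not a handlebody. Assume that there is a homomorphism from $\pi_1(M)$ to the free group of rank $g$ whose composition with $\pi_1(S)\to\pi_1(M)$ is onto. Then there is a Schottky filling $H$ of $S$ such that $V_H<V_M$ on all of $\TS$.
\end{coro}

\begin{proof}
Every epimorphism from $\pi_1(S)$ onto the free group of rank $g$ is induced by the inclusion of $S$ as the boundary of a handlebody $\bar H$, see \cite[Lemma 2.2]{LR}. Ours factors through $\pi_1(M)$, and $\bar H$ is aspherical. So the inclusion $S\to\bar H$ extends to a map $\bar M\to\bar H$. For each $X\in\TS$, apply Theorem \ref{degree} to $M_X$ and $H_X$, which are not isometric.
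\end{proof}

\begin{thebibliography}{MRW16}

\bibitem[Bow93]{Bow} B.~H. Bowditch. Geometrical finiteness for hyperbolic groups. \emph{J. Funct. Anal.} 113 (1993).

\bibitem[BBB19]{BBB1} M.~Bridgeman, J.~Brock and K.~Bromberg. Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume. \emph{Duke Math. J.} 168 (2019).

\bibitem[BBB23]{BBB2} M.~Bridgeman, J.~Brock and K.~Bromberg. The Weil--Petersson gradient flow of renormalized volume and 3-dimensional convex cores. \emph{Geom. Topol.} 27 (2023).

\bibitem[BB24]{BB} M.~Bridgeman and K.~Bromberg. $L^2$-bounds for drilling short geodesics in convex co-compact hyperbolic 3-manifolds. \emph{Adv. Math.} (2024).

\bibitem[Bro04]{Bro} K.~Bromberg. Hyperbolic cone-manifolds, short geodesics, and Schwarzian derivatives. \emph{J. Amer. Math. Soc.} 17 (2004).

\bibitem[Bro86]{Brooks} R.~Brooks. Circle packings and co-compact extensions of Kleinian groups. \emph{Invent. Math.} 86 (1986).

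\bibitem[CGS]{CGS} T.~Cremaschi, V.~Giovannini and J.-M. Schlenker. Filling Riemann surfaces by hyperbolic Schottky manifolds of negative volume. arXiv preprint.

\bibitem[Dum09]{Dum} D.~Dumas. Complex projective structures. In \emph{Handbook of Teichm\"uller theory, Vol.~II}. European Mathematical Society, 2009.

\bibitem[Dun99]{Dun} N.~M. Dunfield. Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds. \emph{Invent. Math.} 136 (1999).

\bibitem[Fra04]{Fra} S.~Francaviglia. Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds. \emph{Int. Math. Res. Not.} (2004).

\bibitem[Gio]{Gio} V.~Giovannini. Adapted renormalized volume for hyperbolic 3-manifolds with compressible boundary. arXiv preprint.

\bibitem[Gro82]{Gro} M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES} 56 (1982).

\bibitem[GMR17]{GMR} C.~Guillarmou, S.~Moroianu and F.~Rochon. Renormalized volume on the Teichm\"uller space of punctured surfaces. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 17 (2017).

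\bibitem[KS08]{KS} K.~Krasnov and J.-M. Schlenker. On the renormalized volume of hyperbolic 3-manifolds. \emph{Comm. Math. Phys.} 279 (2008).

\bibitem[LR02]{LR} C.~J. Leininger and A.~W. Reid. The co-rank conjecture for 3-manifold groups. \emph{Algebr. Geom. Topol.} 2 (2002).

\bibitem[Lou15]{Lou} B.~Loustau. The complex symplectic geometry of the deformation space of complex projective structures. \emph{Geom. Topol.} 19 (2015).

\bibitem[Mar74]{Mar} A.~Marden. The geometry of finitely generated Kleinian groups. \emph{Ann. of Math.} 99 (1974).

\bibitem[MRW16]{MRW} H.~Maxfield, S.~F. Ross and B.~Way. Holographic partition functions and phases for higher genus Riemann surfaces. \emph{Classical Quantum Gravity} 33 (2016).

\bibitem[McM91]{McM1} C.~T. McMullen. Cusps are dense. \emph{Ann. of Math.} 133 (1991).

\bibitem[McM96]{McM2} C.~T. McMullen. \emph{Renormalization and 3-manifolds which fiber over the circle}. Annals of Mathematics Studies 142, Princeton University Press, 1996.

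\bibitem[Mye93]{Mye} R.~Myers. Excellent 1-manifolds in compact 3-manifolds. \emph{Topology Appl.} 49 (1993).

\bibitem[Sch13]{Sch} J.-M. Schlenker. The renormalized volume and the volume of the convex core of quasifuchsian manifolds. \emph{Math. Res. Lett.} 20 (2013).

\bibitem[SW22]{SW} J.-M. Schlenker and E.~Witten. No ensemble averaging below the black hole threshold. \emph{J. High Energy Phys.} (2022).

\bibitem[Som81]{Som} T.~Soma. The Gromov invariant of links. \emph{Invent. Math.} 64 (1981).

\bibitem[TT03]{TT} L.~A. Takhtajan and L.-P. Teo. Liouville action and Weil--Petersson metric on deformation spaces, global Kleinian reciprocity and holography. \emph{Comm. Math. Phys.} 239 (2003).

\bibitem[Thu80]{Thu} W.~P. Thurston. \emph{The geometry and topology of three-manifolds}. Lecture notes, Princeton University, 1980.

\bibitem[VP]{VP} F.~Vargas Pallete. Additive continuity of the renormalized volume under geometric limits. arXiv preprint.

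\bibitem[Yin08]{Yin} X.~Yin. On non-handlebody instantons in 3D gravity. \emph{J. High Energy Phys.} (2008).

\end{thebibliography}

\end{document}
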